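\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{mthm}{Theorem}
\newtheorem{quest}[mthm]{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\Lb}{\bar{\mathcal L}}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Cc}{\mathcal C_0}
\newcommand{\Op}{O_\prec}
\newcommand{\Oi}{O_{\rm int}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

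\title[Wall laws and the Bourgain--Spencer threshold]{Wall laws and the sharp Bourgain--Spencer threshold for nonlinear stochastic homogenization in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bourgain--Spencer problem asks how accurately the ensemble average of the solution of a random elliptic equation obeys a local effective equation. It has been studied for linear equations in the whole space. We solve it for the Dirichlet problem in smooth bounded domains of $\R^d$, for scalar monotone equations, linear or not, of arbitrary contrast. We construct higher-order bulk operators and wall laws that depend only on the law of the medium and describe the average in the interior with error $\e^d$, up to logarithms. The exponent $d$ is optimal, even for linear equations of small contrast, so the exponent $2d$ conjectured in the whole space does not survive a boundary. Beyond this threshold, the average and the moments of the solution still have asymptotic expansions to all orders in $\e$ and $\log\e$. The medium is a smooth function of a Gaussian field with finite range of dependence.

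\bigskip\noindent
{\sc MSC-class:} 35B27, 35J62, 35C20, 35R60, 60H07.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\ge2$, let $U\subset\R^d$ be a bounded domain with $C^\infty$ boundary, and let $p\mapsto A(y,p)$ be a stationary random field of uniformly monotone maps, as in Section~\ref{sec:as}. For $f\in C^\infty(\bar U)$ and $g\in C^\infty(\partial U)$, we study the solution of
\begin{equation}\label{eq:main}
-\nabla\cdot A(\tfrac\cdot\e,\nabla u_\e)=f\quad\text{in }U,\qquad u_\e=g\quad\text{on }\partial U.
\end{equation}
As $\e\downarrow0$, it converges to the solution of the same problem with a deterministic homogenized map $\bar A$. Our subject is the behavior of the ensemble average $\E[u_\e]$ beyond this limit.

For linear equations in the whole space, much is known. Higher-order correctors describe the solution up to the size $\e^{d/2}$ of its fluctuations \cite{Gu,DO}. Bourgain \cite{B} discovered that the average is better behaved. His result, sharpened by Kim and Lemm \cite{KL}, led to the Bourgain--Spencer conjecture \cite{DGL}: the average should satisfy a constant-coefficient differential equation with accuracy $\e^{2d-}$. At small contrast this is known with a small loss in the exponent \cite{KL,DLP}; see also \cite{CD} on averaged Green's functions. At arbitrary contrast, Duerinckx \cite{D} reached $\e^{d-}$ by means of correctors that are distributions on the probability space, and left open whether this exponent is optimal. That work is our starting point.

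These results rest on linearity and translation invariance, which make the averaged solution operator a Fourier multiplier. Without either property, the results we know of stop at accuracy $O(\e)$. For nonlinear equations, optimal first-order rates are proved in \cite{FN,CG}, following the algebraic rates of \cite{AS}. In a domain, a boundary layer can shift the solution by $O(\e)$ everywhere. Its size and regularity are studied in \cite{AKM,FR,BFJR1,BFJR2}. To go further one needs \emph{wall laws}, that is, corrections to the boundary condition. These are delicate even in periodic media. There the first correction is known in uniformly convex domains \cite{GM,AKMP,SZ}, and in polygons it may depend on the sequence $\e\downarrow0$ \cite{MV}. For a finite sample of material, the Bourgain--Spencer problem thus reads as follows.

\begin{quest}\label{q}
To which order in $\e$ is $\E[u_\e]$ described, inside $U$, by a differential equation and a differential boundary condition that are determined by the law of $A$ alone?
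\end{quest}

We show that the answer is $\e^d$, up to logarithms. Theorem~\ref{th:wall} gives the bulk equation and the wall laws, for nonlinear equations in any smooth domain. Theorem~\ref{th:opt} shows that no such description has error $o(\e^d)$. Theorem~\ref{th:all} shows that an asymptotic expansion nevertheless exists to all orders. The proof constructs neither higher-order correctors nor random half-space boundary layers. It has three parts.
\begin{enumerate}[(i)]
\item \emph{Screening.} We penalize local averages of the solution on a scale $\rho=\e^\gamma$, with $\gamma$ small. The penalized problem is local on that scale, and $u_\e$ is recovered from it by a rapidly converging iteration.
\item \emph{Regularity in law.} Freeze the ratio $r=\rho/\e$ and measure lengths in units of $\rho$. Then $\rho$ enters only through the slow variation of the data and of the boundary. A given realization is very sensitive to a deformation of the boundary. Its law is not, because the white noise can be deformed as well. Averaged quantities are therefore smooth in $\rho$.
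\item \emph{Gluing.} This gives an expansion on each dyadic range of $\e$, with coefficients depending on $r$. Consecutive ranges overlap, which forces the coefficients to converge.
\end{enumerate}

Several ingredients come from elsewhere. The penalization is a block-spin transformation as in \cite{GK}, and the iteration is a relative of the scheme in \cite{AHKM}. Large-scale regularity for linearized equations was developed in \cite{AFK}; we prove the version we need, up to the boundary, by the method of \cite{AL}. Differentiation with respect to a Gaussian law was used in \cite{CJOX} to compute the bias of periodization, a finite-size effect of the same order as in Theorem~\ref{th:opt}. Our treatment of multiscale integrals follows \cite{H,BS,Co}.

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item Constants may depend on the law of $A$, the domain, the data and any fixed indices, but never on $\e$ or $\rho$. Balls are denoted by $B_t(x)$.
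\item We write $Y\prec\Lambda$ if $\|Y\|_{L^q(\Omega)}\lesssim_{q,\delta}\e^{-\delta}\Lambda$ for all $q<\infty$ and $\delta>0$. This is stable under products and under maxima of $\e^{-C}$ terms. A function is $\Op(\Lambda)$ if its supremum norm is $\prec\Lambda$. The letter $X$ denotes a random constant with $1\le X\prec1$, which may change from line to line.
\item A quantity is \emph{negligible} if it is $\prec\e^N$ for all $N$. An event is \emph{overwhelming} if its complement has negligible probability. For quantities that are $\prec\e^{-C}$, it suffices to argue on overwhelming events, such as $\{X\le\e^{-\delta}\}$.
\item The function $\dd\in C^\infty(\bar U)$ equals $\operatorname{dist}(\cdot,\partial U)$ near $\partial U$ and satisfies $0<\dd\le1\wedge\operatorname{dist}(\cdot,\partial U)$ in $U$. The inner normal is $\nu=\nabla\dd$.
\item With the exponent $\alpha$ of \eqref{eq:local} below, $|F|_x$ is the norm $\|F\|_{L^\infty}+\e^\alpha[F]_{C^\alpha}$ on $U\cap B_\e(x)$.
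\end{enumerate}

\section{Main results}

\subsection{Assumptions}\label{sec:as}
Let $\xi$ be an $\R^\kappa$-valued white noise on $\R^d$, let $\Cc\in C_c^\infty(\R^d)^{\kappa\times\kappa}$, and set $G=\Cc*\xi$. We assume that
\[A(y,p)=A_0\big(\omega_0(G(y)),p\big).\]
Here $\omega_0\in C_b^\infty(\R^\kappa)$ takes values in the unit ball $\mathbb B$ of a Euclidean space, and for some $\lambda>0$,
\[A_0(\cdot,0)=0,\qquad\partial_pA_0\in C_b^\infty(\mathbb B\times\R^d),\qquad e\cdot\partial_pA_0\,e\ge\lambda|e|^2\quad\text{for all }e\in\R^d.\]
We assume no smallness, symmetry or variational structure.

\subsection{Bulk equation and wall laws}
A \emph{bulk operator of weight $m$} is a finite sum of terms
\[c(\nabla u)\prod_i\partial^{\alpha_i}u,\qquad|\alpha_i|\ge2,\qquad\sum_i(|\alpha_i|-1)=m,\]
with $c\in C^\infty(\R^d)$. A \emph{wall operator of weight $m$} is defined on $\partial U$ in the same way, except that $c$ is a smooth function of $(\nabla u,\nu)$ and each factor may be $\partial^{\alpha_i}u$ or $\partial^{\alpha_i}\dd$. The effective problem takes the form
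\begin{equation}\label{eq:eff}
-\nabla\cdot\bar A(\nabla\bar u)+\sum_{n=1}^{d-1}\e^n\Fc_n[\bar u]=f\quad\text{in }U,\qquad
\bar u+\sum_{n=1}^{d-1}\e^n\Wc_n[\bar u]=g\quad\text{on }\partial U.
\end{equation}
We solve it order by order. There is a unique polynomial $\bar u^\e=\sum_{n=0}^{d-1}\e^n\bar u_n$ with $\bar u_n\in C^\infty(\bar U)$ that satisfies \eqref{eq:eff} up to $O(\e^d)$. Indeed, $\bar u_0$ is the homogenized solution, and each further $\bar u_n$ solves a Dirichlet problem for the linear operator $-\nabla\cdot\partial_p\bar A(\nabla\bar u_0)\nabla$.

\begin{mthm}[Local effective description]\label{th:wall}
The map $\bar A$ is smooth. For $1\le n<d$ there are a bulk operator $\Fc_n$ of weight $n+1$ and a wall operator $\Wc_n$ of weight $n-1$, depending only on the law of $A$, such that for all $U,f,g$, all $V\Subset U$, $m\ge0$ and $\delta>0$,
\begin{equation}\label{eq:th1}
\|\E[u_\e]-\bar u^\e\|_{C^m(V)}\lesssim\e^{d-\delta}.
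\end{equation}
Moreover, $\int_U\psi\,(u_\e-\bar u^\e)\prec\e^{d/2}$ for all $\psi\in C_c^\infty(U)$.
\end{mthm}

\subsection{Optimality}
The next result applies for instance to $A(y,p)=(1+c\tanh G(y))p$ with any $0<c<1$.

\begin{mthm}[Locality fails at order $d$]\label{th:opt}
Let $\kappa=1$, $\int\Cc\ne0$, and $A(y,p)=a_0(G(y))p$, where $a_0$ is symmetric and $a_0'$ is positive definite. Let $U\Subset U'$ be smooth bounded domains and let $0\ne\bar u\in C_c^\infty(U)$. Let $f_\e$ be any deterministic functions supported in $V=\operatorname{supp}\bar u$ that converge in $L^2$ to $-\nabla\cdot\bar A(\nabla\bar u)$. Then the solutions $u_\e$ in $U$ and $u_\e'$ in $U'$, with right-hand side $f_\e$ and zero boundary values, satisfy
\[\liminf_{\e\downarrow0}\ \e^{-d}\,\|\E[u_\e']-\E[u_\e]\|_{L^2(V)}>0.\]
\end{mthm}

This rules out any continuation of \eqref{eq:eff} by linear differential operators with error $o(\e^d)$. Indeed, let $f_\e$ be the image of $\bar u$ under the proposed bulk operator. Since $\bar u$ vanishes near both boundaries, it satisfies every wall law with $g=0$. Both averages would then equal $\bar u+o(\e^d)$ on $V$.

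\subsection{Expansion to all orders}
Let $\Pc_J$ be the span of the functions $\e^j(\log\e)^l$ with integers $|j|\le J$ and $0\le l\le J$. A function $F(\e)$ with values in a Banach space $\mathcal X$ has a \emph{complete expansion} if for every $N$ there are $J$ and $P\in\Pc_J\otimes\mathcal X$ with $\|F(\e)-P(\e)\|_{\mathcal X}\lesssim\e^N$. Negative powers cannot occur if $F$ is bounded, as is the case below.

\begin{mthm}[Complete expansion]\label{th:all}
For all $V\Subset U$ and $m\ge0$, the average $\E[u_\e]$ has a complete expansion in $C^m(\bar V)$. For all $\psi_1,\dots,\psi_l\in C_c^\infty(U)$, the moment $\E\big[\prod_i\int_U\psi_iu_\e\big]$ has a complete expansion, and hence so does every cumulant.
\end{mthm}

\begin{rems}\
\begin{enumerate}[(a)]
\item \emph{Logarithmic loss.} By Theorem~\ref{th:all}, the right-hand side of \eqref{eq:th1} improves to $\e^d|\log\e|^C$ for some $C$.
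\item \emph{The first wall laws.} The operator $\Wc_1$ is a smooth function of $(\nabla\bar u,\nu)$, and curvature first appears in $\Wc_2$. For $d\ge3$, Theorem~\ref{th:wall} shows that $\e^{-1}\int_U\psi(u_\e-\bar u_0)$ converges in probability to $\int_U\psi\bar u_1$. This is a random and nonlinear counterpart of \cite{GM}, with no convexity assumption on $U$.
\item \emph{Scope.} Our medium is smoother and has shorter correlations than that of \cite{D}. We use De Giorgi's theory and so treat only scalar equations. Theorem~\ref{th:opt} concerns domains, and we make no claim about the conjecture in the whole space.
\end{enumerate}
\end{rems}

\section{Preliminary: the screened problem}\label{sec:screen}

A \emph{configuration} consists of a domain $U$, a function $\bar u\in C^\infty(\bar U)$, and data $f_\e,g_\e$ that are polynomials in $\e$ with smooth coefficients, such that
\[f_0=-\nabla\cdot\bar A(\nabla\bar u),\qquad g_0=\bar u|_{\partial U}.\]
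We write $u_\e$ for the solution of \eqref{eq:main} with these data. We set $\bar a=\partial_p\bar A(\nabla\bar u)$ and $\Lb=-\nabla\cdot\bar a\nabla$, and we invert $\Lb$ with zero boundary values. Estimates are uniform over \emph{smooth families}, that is, configurations whose domain and functions depend smoothly on a parameter $\tau$ in a compact cube.

We do not yet know that $\bar A$ is smooth, so this section is to be read twice. In the first reading, $\bar u$ is affine and $\bar A$ is replaced by its mollification $\bar A^\eta$ at scale $\eta=\e^{1/2}$. Then $\bar A^\eta(\nabla\bar u)$ and $\bar a$ are constant, and no smoothness of $\bar A$ is used. This gives Corollary~\ref{cor:smooth}, after which the section applies to all configurations.

\subsection{First-order correctors}
The only result we import from quantitative homogenization is the following. It is contained in the estimates on correctors and on their differences in \cite{FN}, which are proved there for massive approximations, uniformly in the mass.

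\begin{thm}[\cite{FN}]\label{th:FN}
The map $\bar A$ is Lipschitz and uniformly monotone. There are correctors $\phi_p$ and skew-symmetric flux correctors $\sigma_p$, with mean zero on $B_1(0)$ and vanishing for $p=0$, such that
\[A(\cdot,p+\nabla\phi_p)=\bar A(p)+\nabla\cdot\sigma_p,\qquad-\triangle\sigma_p=\nabla\times A(\cdot,p+\nabla\phi_p).\]
For $p,p'$ in a bounded set, $q<\infty$ and $\delta>0$,
\[\big\|(\phi_p,\sigma_p)-(\phi_{p'},\sigma_{p'})\big\|_{L^q(\Omega;L^2(B_1(y)))}\lesssim|p-p'|\,(1+|y|)^\delta.\]
\end{thm}

We also use classical regularity on the microscopic scale \cite{GG}. There is $\alpha\in(0,1)$ such that, if $-\nabla\cdot A(\frac\cdot\e,\nabla w)=h$ in $U\cap B_{2\e}(x)$ and $w=g$ on $\partial U\cap B_{2\e}(x)$, then
\begin{equation}\label{eq:local}
|\nabla w|_x\le X\big(\|g\|_{C^2}+\e\|h\|_{L^\infty}+\e^{-1}\operatorname{osc}_{U\cap B_{2\e}(x)}w\big).
\end{equation}
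The constant is polynomial in $Y=1+\sup_{|y|\lesssim1/\e}|\nabla G|\prec1$, as one sees by working on balls of radius $\e/Y$. For the same reason, constants in linear Schauder estimates are polynomial in the H\"older norm of the coefficients.

\begin{lem}\label{lem:2sc}
There are $\tilde u=\bar u+\Op(\e)$ with $\nabla\tilde u=\Op(1)$, and a skew-symmetric field $\Sigma=\Op(\e)$, such that
\begin{equation}\label{eq:2sc}
A(\tfrac\cdot\e,\nabla\tilde u)=\bar A(\nabla\bar u)+\nabla\cdot\Sigma+\Op(\e).
\end{equation}
Set $\tilde a=\partial_pA(\frac\cdot\e,\nabla\tilde u)$. There are functions $\phi_i'$ with $\phi_i',\e\nabla\phi_i'=\Op(1)$ such that, for all $\bar z\in C^2(\bar U)$, the function $\tilde z=\bar z+\e\sum_i\phi_i'\partial_i\bar z$ satisfies
\begin{equation}\label{eq:2sclin}
\nabla\cdot\tilde a\nabla\tilde z=\nabla\cdot(\bar a\nabla\bar z+E),\qquad|E|\le X(\e^{1/2}|\nabla\bar z|+\e|\nabla^2\bar z|).
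\end{equation}
\end{lem}

\begin{proof}
De Giorgi's estimate and the interior version of \eqref{eq:local} bound $\nabla\phi_p$ locally in $C^\alpha$. Differences of correctors solve linear equations with H\"older coefficients. Hence Theorem~\ref{th:FN} holds with $C^{1,\alpha}(B_1(y))$ in place of $L^2(B_1(y))$. By Kolmogorov's continuity theorem, the oscillation of $p\mapsto(\phi_p,\nabla\phi_p,\sigma_p)$ over balls of radius $\eta=\e^{1/2}$ is $\Op(\eta)$ on $\{|p|\lesssim1,|y|\lesssim1/\e\}$.

Let a superscript $\eta$ denote convolution in $p$ with an even mollifier at scale $\eta$. Then $(\phi^\eta,\nabla\phi^\eta,\sigma^\eta)$ and its first $p$-derivatives are $\Op(1)$, and its second $p$-derivatives are $\Op(\eta^{-1})$. Set $Q_p=p+\nabla\phi_p$. For $|p'-p|\le\eta$, Taylor's formula gives
\[\bar A(p')+\nabla\cdot\sigma_{p'}=A(\cdot,Q_p^\eta)+\partial_pA(\cdot,Q_p^\eta)(Q_{p'}-Q_p^\eta)+\Op(\eta^2).\]
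Integrating in $p'$ against the mollifier and against its gradient, we find
\begin{align*}
A(\cdot,Q^\eta)&=\bar A^\eta+\nabla\cdot\sigma^\eta+\Op(\eta^2),\\
\partial_pA(\cdot,Q^\eta)\,\partial_{p_i}Q^\eta&=\partial_{p_i}\bar A^\eta+\nabla\cdot\partial_{p_i}\sigma^\eta+\Op(\eta).
\end{align*}
Define $\tilde u=\bar u+\e\phi^\eta$, $\Sigma=\e\sigma^\eta$, $\phi_i'=\partial_{p_i}\phi^\eta$ and $\sigma_i'=\partial_{p_i}\sigma^\eta$, all evaluated at $(p,y)=(\nabla\bar u(x),x/\e)$. The chain rule gives \eqref{eq:2sc}, since $\bar A^\eta-\bar A=O(\eta^2)$ when $\bar A$ is smooth. It also gives
\[\tilde a(e_i+\e\nabla\phi_i')=\bar ae_i+\e\nabla\cdot\sigma_i'+\Op(\eta+\e/\eta).\]
Skew-symmetry yields $\nabla\cdot((\nabla\cdot\sigma_i')\partial_i\bar z)=-\nabla\cdot(\sigma_i'\nabla\partial_i\bar z)$, and \eqref{eq:2sclin} follows.
\end{proof}

\subsection{Screening}
Fix an even function $\theta\in C_c^\infty(B_1(0))$ with integral $1$ whose moments of orders $1,\dots,M_0$ vanish. The integer $M_0$ is chosen later and affects only multiplicative constants. Fix a smooth cutoff $\zeta$ equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. For $\e^{1/2}\le\rho\le1$, define operators on $L^2(U)$ by
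\[Sz=\zeta(\dd/\rho)\ \rho^{-d}\theta(\cdot/\rho)*z,\qquad\Mc=\rho^{-2}S^*S.\]
For small $\rho$, the function $Sz$ depends only on the values of $z$ on $\{\dd\ge\rho\}$. Given $v\in L^\infty(U)$, the \emph{screened problem}
\begin{equation}\label{eq:screen}
-\nabla\cdot A(\tfrac\cdot\e,\nabla w)+\Mc(w-\bar u)=f_\e+\rho^{-2}S^*v\quad\text{in }U,\qquad w=g_\e\quad\text{on }\partial U,
\end{equation}
has a unique solution by monotonicity. We set $\Psi(v)=S(w-\bar u)$. By construction,
\begin{equation}\label{eq:fix}
v_*:=S(u_\e-\bar u)\qquad\text{satisfies}\qquad v_*=\Psi(v_*).
\end{equation}
For $\rho=1$ we have $S=0$, so the estimates below also cover the original problem.

\begin{lem}\label{lem:screen}
Let $b$ be a bounded, uniformly elliptic matrix field. If $z\in H_0^1(U)$ solves $-\nabla\cdot b\nabla z+\Mc z=\nabla\cdot F+h$, then
\[|z(x)|\lesssim\sup_ye^{-c|x-y|/\rho}\big(\rho|F(y)|+\rho^2|h(y)|\big).\]
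For nonzero boundary values, one adds $\|z\|_{L^\infty(\partial U)}$ on the right.
\end{lem}

\begin{proof}
The Poincar\'e and Hardy inequalities give $\|z\|_{L^2}\lesssim\rho\|\nabla z\|_{L^2}+\|Sz\|_{L^2}$ on $H_0^1(U)$. Test the equation with $m^2z$, where $m=e^{-2c|\cdot-x|/\rho}$. As $S$ has range $\rho$, we have $\langle Sz,S(m^2z)\rangle=\|S(mz)\|_{L^2}^2+O(c)\|mz\|_{L^2}^2$. For small $c$ this yields
\[\|mz\|_{L^2}\lesssim\rho\|mF\|_{L^2}+\rho^2\|mh\|_{L^2}.\]
In particular $\Mc z$ is controlled pointwise, and De Giorgi's estimate on $B_\rho(x)$ concludes. For nonzero boundary values, subtract their $b$-harmonic extension and use the maximum principle.
\end{proof}

\begin{prop}\label{prop:reg}
Let $w$ solve \eqref{eq:screen} with $v=0$. Set $a=\partial_pA(\frac\cdot\e,\nabla w)$ and $\mathcal L=-\nabla\cdot a\nabla$.
\begin{enumerate}[(i)]
\item We have $w-\bar u=\Op(\e)$ and $\sup_x|\nabla w|_x\prec1$.
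\item If $(\mathcal L+\Mc)z=(\Lb+\Mc)\bar z$ and $z-\bar z\in H_0^1(U)$, then $\|z-\bar z\|_{L^2}\le X\e^{1/2}\|\bar z\|_{C^2}$.
\item If $z\in H_0^1(U)$ solves $(\mathcal L+\Mc)z=\nabla\cdot F+h$, or the adjoint equation, then
\[\rho^{-1}|z(x)|+|\nabla z|_x\le X\sup_ye^{-c|x-y|/\rho}\big(|F|_y+\rho|h(y)|\big).\]
\end{enumerate}
\end{prop}

\begin{proof}
The proof has three steps.

\step1 Proof of (i).
By \eqref{eq:2sc}, the difference $w-\tilde u$ solves an equation as in Lemma~\ref{lem:screen}, with $F=\Op(\e)$, $h=\Op(\e\rho^{-2})$ and boundary values $\Op(\e)$. Hence $w-\tilde u=\Op(\e)$, and \eqref{eq:local} bounds the gradient.

\step2 Proof of (ii).
Apply Caccioppoli's inequality to $w-\tilde u$, with a cutoff that vanishes within distance $\e$ of $\partial U$, and use the pointwise gradient bounds in the remaining layer. Since $\e\rho^{-2}\le1$, this gives
\begin{equation}\label{eq:close}
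\fint_{U\cap B_t(x)}|\nabla(w-\tilde u)|^2\le X\frac\e t\qquad\text{for all }x\in\bar U,\ \e\le t\le1.
\end{equation}
As $|a-\tilde a|\lesssim|\nabla(w-\tilde u)|$, we deduce from \eqref{eq:2sclin} that
\begin{equation}\label{eq:osc}
\begin{gathered}
\nabla\cdot a\nabla\tilde z=\nabla\cdot(\bar a\nabla\bar z+E'),\\
\Big(\fint_{U\cap B_t(x)}|E'|^2\Big)^{\frac12}\le X\Big(\frac\e t\Big)^{\frac12}\big(\|\nabla\bar z\|_{L^\infty}+t\|\nabla^2\bar z\|_{L^\infty}\big).
\end{gathered}
\end{equation}
Cutting off $\tilde z-\bar z$ within distance $\e$ of $\partial U$ changes $\tilde z$ by at most $X\e^{1/2}\|\bar z\|_{C^2}$ in $H^1$. In the energy estimate for $z-\tilde z$, the term $\Mc(\tilde z-\bar z)$ contributes at most $X\e\rho^{-1}\|\bar z\|_{C^2}$. This proves (ii).

\step3 Proof of (iii).
Extend $z$ by zero and set $D(t)=t^{-1}\inf_{c\in\R}(\fint_{B_t(x)}|z-c|^2)^{1/2}$. If $z$ is $\bar a$-harmonic in $U\cap B_t(x)$ and vanishes on $B_t(x)\setminus U$, the classical Lipschitz estimate gives $D(\vartheta t)\le C_0D(t)$ for $\vartheta\le\frac14$. Fix a small $\delta>0$ and choose $\vartheta$ with $\vartheta^{-\delta}>2C_0$. We work on the event that the constants $X$ in Lemma~\ref{lem:2sc} and \eqref{eq:osc} are at most $\e^{-\delta/4}$. We claim that, for small $\e$ and $\e^{1-\delta}\le t\le1$, all $a$-harmonic functions of this kind satisfy
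\[D(\vartheta t)\le\vartheta^{-\delta}D(t).\]

Otherwise, take a sequence of counterexamples with $\e\to0$, rescale $B_t(x)$ to the unit ball, and normalize $D(t)=1$. Along a subsequence, the rescaled domains and fields $\bar a$ converge, and the rescaled fields $a$ $H$-converge to some $a_*$ \cite{MT}. Apply \eqref{eq:osc} to any test function $\bar z$ supported in the limit domain. After rescaling, $E'$ and $\tilde z-\bar z$ tend to $0$ in $L^2$, and $\tilde z$ is bounded in $H^1$ by the energy estimate. Hence $\nabla\cdot a_*\nabla$ coincides with the limit of $\nabla\cdot\bar a\nabla$. By Caccioppoli's inequality, the counterexamples converge locally in $L^2$, up to constants and along a subsequence, to a solution for this operator that vanishes outside the limit domain. This contradicts the choice of $\vartheta$. The claim also holds for the transpose of $a$, because $H$-convergence commutes with transposition.

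By the energy estimate, a right-hand side adds $C(\sup|F|+t\sup|h-\Mc z|)$ to the bound on $D(\vartheta t)$, with suprema over $B_t(x)$. We iterate from $t=\rho$ down to $\e^{1-\delta}$, lose a factor $\e^{-C\delta}$ to reach the scale $\e$, and apply the Schauder estimate there. The result is
\[|\nabla z|_x\le X\e^{-C\delta}\sup_{y\in B_{3\rho}(x)}\big(\rho^{-1}|z(y)|+|F|_y+\rho|h(y)|\big).\]
Outside our event, the Schauder estimate alone gives this with $\e^{-C}$ in place of $\e^{-C\delta}$. Since $\delta$ is arbitrary, Lemma~\ref{lem:screen} yields (iii).
\end{proof}

\subsection{Consequences}
Write the solution of \eqref{eq:screen} with source $v$ as $w+z$, with $w$ as above. Then
\[z=(\mathcal L+\Mc)^{-1}\big(\rho^{-2}S^*v+\nabla\cdot N(\nabla z)\big),\qquad N(q)=A(\tfrac\cdot\e,\nabla w+q)-A(\tfrac\cdot\e,\nabla w)-aq.\]
The map $N$ vanishes to second order at $0$. It is smooth for the norm $\sup_x|\cdot|_x$, and each of its derivatives is $\prec1$ on the unit ball. By Proposition~\ref{prop:reg}(iii) and the implicit function theorem, for every $k\ge1$ there is $X$ such that
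\begin{equation}\label{eq:taylor}
\|D^k\Psi(v)\|_{(L^\infty)^k\to L^\infty}\le X\rho^{1-k}\qquad\text{if }\|v\|_{L^\infty}\le\rho/X.
\end{equation}
The same argument with $\rho=1$ shows that $u_\e$ depends smoothly on the data in $L^\infty(U)\times C^2(\partial U)$. On a ball of radius $1/X$, its derivatives are bounded by $X$ in $W^{1,\infty}(U)$.

\begin{cor}\label{cor:smooth}
The map $\bar A$ is smooth.
\end{cor}

\begin{proof}
Take $f=0$ and $g=p\cdot x$, and set $\bar A_\e(p)=\E\fint_UA(\frac\cdot\e,\nabla u_\e)$. By \eqref{eq:2sc} and \eqref{eq:close}, $\bar A_\e-\bar A\prec\e^{1/2}$ locally uniformly in $p$. We have just seen that $\partial_p^k\bar A_\e\prec1$ for all $k$. Interpolation gives $\bar A_\e-\bar A_{2\e}=O(\e^{1/4})$ in every $C^k_{\rm loc}$, and we sum over dyadic $\e$.
\end{proof}

For convex Lagrangians this corollary is due to \cite{AFK}, under slightly different assumptions. It implies that the homogenized solution is smooth up to the boundary, so all smooth $f,g$ define a configuration.

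We call $\Psi_k=D^k\Psi(0)$ the \emph{vertices}, and write $\Psi_k(x_0,\dots,x_k)$ for their kernels. These kernels are smooth, because every variable enters through the kernel of $S$. We also set
\[\bar\Psi=\rho^{-2}S(\Lb+\Mc)^{-1}S^*,\qquad\Gamma=\rho^{-2}S\Lb^{-1}S^*.\]
With operator norms taken on $L^\infty(U)$, we have
\begin{equation}\label{eq:contr}
(1+\Gamma)(1-\bar\Psi)=1,\qquad\|\bar\Psi\|\lesssim1,\qquad\|\Gamma\|\lesssim\rho^{-2},\qquad\|\Psi_1-\bar\Psi\|\prec\e^{1/2}\rho^{-3-d/2}.
\end{equation}
The first relation is the resolvent identity, and the next two follow from Lemma~\ref{lem:screen}. For the last, apply Proposition~\ref{prop:reg}(ii) to $\bar z=\rho^{-2}(\Lb+\Mc)^{-1}S^*v$, which satisfies $\|\bar z\|_{C^2}\lesssim\rho^{-3}\|v\|_{L^\infty}$. Proposition~\ref{prop:reg}(i) also gives $\Psi_0,v_*=\Op(\e)$.

\begin{lem}[Fluctuations]\label{lem:fluct}
For all $\psi\in L^\infty(U)$, we have $\int_U\psi(u_\e-\E u_\e)\prec\e^{d/2}\|\psi\|_{L^\infty}$. Moreover, for some $C=C(d)$,
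\[\|v_*-\E v_*\|_{L^\infty}\prec\e^{d/2}\rho^{-C},\qquad\Psi_1(x,y)-\E\Psi_1(x,y)\prec\e^{d/2}\rho^{-C}.\]
\end{lem}

\begin{proof}
Suppose that the variation of a random variable $Y$ under a variation $\dot G$ of $G$ is $\int_U\mathfrak f\cdot\dot G(\frac\cdot\e)$. Its Malliavin derivative is then $O(\e^d\|\mathfrak f\|_{L^\infty})$ and is supported in a ball of radius $C/\e$. The Gaussian Poincar\'e inequality in $L^q$ gives
\[\|Y-\E Y\|_{L^q(\Omega)}\lesssim\e^{d/2}\|\mathfrak f\|_{L^q(\Omega;L^\infty)}.\]

For $Y=\int\psi u_\e$, we have $\mathfrak f=-\nabla z^*\cdot\partial_GA$, where $z^*$ solves the adjoint linearized equation with source $\psi$. Proposition~\ref{prop:reg} with $\rho=1$ gives the first claim. Applying it to $v_*(x)$ and $\nabla v_*(x)$ and using the Sobolev embedding gives the second.

Finally, let $z=\rho^{-2}(\mathcal L+\Mc)^{-1}S(y,\cdot)$ and $z^*=(\mathcal L^*+\Mc)^{-1}S(x,\cdot)$. The variation of $\Psi_1(x,y)$ is
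\[-\int_U\nabla z^*\cdot\big(\partial_G\partial_pA\,\dot G+\partial_p^2A\,\nabla\dot w\big)\nabla z,\qquad\text{where }(\mathcal L+\Mc)\dot w=\nabla\cdot(\partial_GA\,\dot G).\]
The second term has the form $\int F\cdot\nabla\dot w$ with $\sup_x|F|_x\prec\rho^{-C}$. One more adjoint equation, with source $\nabla\cdot F$, puts it in the required form with $\mathfrak f=\Op(\rho^{-C})$.
\end{proof}

\section{Functional setup}
This section is deterministic.

\subsection{Local kernels}
\begin{defin}
A \emph{local kernel} is a family $(K_t)_{0<t\le1}$ of functions of $\mathbf x=(x_1,\dots,x_n)\in\bar U^n$ of the form
\[K_t(\mathbf x)=\Phi^{\rm int}\Big(\mathbf x,t;\frac{x_2-x_1}t,\dots,\frac{x_n-x_1}t\Big)+\Phi^{\rm bd}\Big(\mathbf x,t;\frac{x_2-x_1}t,\dots,\frac{x_n-x_1}t,\frac{\dd(x_1)}t\Big).\]
The two \emph{profiles} are smooth functions of $(\mathbf x,t)\in\bar U^n\times[0,1]$ with values in the Schwartz space of the remaining variables. We write $\|K\|_M$ for the supremum of their derivatives of order at most $M$, with polynomial weights of degree $M$.
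\end{defin}

The kernel of $\rho^dS$ is local at $t=\rho$. The kernel of $t^de^{-t^2\Lb}$, with Dirichlet conditions, is also local. This is the classical description of the heat kernel for an elliptic operator with smooth coefficients on a smooth domain; see \cite{Gr} and the exposition \cite{Gri}.

\begin{lem}\label{lem:Gamma}\
\begin{enumerate}[(i)]
\item There are local kernels $K,K'$ and a kernel $R\in C^\infty(\bar U^2)$ such that, as operators,
\[\rho^2\Gamma=\rho^{2-d}K'_\rho S^*+S\Big(R+\int_\rho^1t^{1-d}K_t\,dt\Big)S^*.\]
\item Let $K$ be a local kernel with $n=1$. For every $M$ there are $J$ and $b_j\in C^\infty(\bar U)$ such that
\[(1+\Gamma)K_\rho=\sum_{j=-2}^J\rho^jb_j+O(\rho^M)\qquad\text{on }\{\dd\ge\tfrac12\rho^{1/2}\}.\]
The constant in the remainder and each norm $\|b_j\|_{C^m(\bar U)}$ are bounded by a seminorm of $K$, and $J$ depends only on $M$.
\end{enumerate}
\end{lem}

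\begin{proof}
For (i), write $\Lb^{-1}=e^{-\Lb}\Lb^{-1}+\int_0^12te^{-t^2\Lb}dt$. The first term has a smooth kernel. To treat $t=s\rho$ with $0<s\le1$, we check that $\rho^dSe^{-t^2\Lb}$ is local, uniformly in $s$. Extend the heat profiles smoothly in $\mathbf x$ and substitute $x'=y-tz$ in the composition. This gives the kernel
\[\zeta\Big(\frac{\dd(x)}\rho\Big)\int_{\R^d}\theta\Big(\frac{x-y}\rho+sz\Big)\Big(\Phi^{\rm int}(x',y,t;z)+\Phi^{\rm bd}\Big(x',y,t;z,\frac{\dd(x')}{s\rho}\Big)\Big)dz.\]
The integrand is supported where $x'\in U$ and $\dd(x')\gtrsim\rho$. On that set, the last term is a Schwartz function of $(z,\dd(x')/\rho)$, uniformly in $s$. Finally, $(\dd(x')-\dd(x))/\rho$ is linear in $(x'-x)/\rho$ with smooth coefficients. So the kernel is local.

For (ii), the same substitution shows that $S^*K_\rho$ is local. By Taylor's formula it equals, up to any power of $\rho$, a polynomial $\sum_j\rho^j(h_j(x)+\ell_j(x',\dd/\rho))$. Here $x'$ is the projection of $x$ on $\partial U$, $h_j\in C^\infty(\bar U)$, and $\ell_j(x',s)$ is a Schwartz function of $s\ge0$. In the variables $(x',s)$,
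\[\rho^2\Lb=-(\nu\cdot\bar a\nu)(x')\,\partial_s^2+O(\rho),\]
and the higher-order terms have polynomial coefficients in $s$. The operator $\partial_s^2$ is invertible on Schwartz functions on $[0,\infty)$, by integration from infinity. Solving order by order, we find a polynomial $Z_\rho$ in $\rho$, with coefficients of the same type as $\ell_j$, such that $\Lb Z_\rho=\sum_j\rho^j\ell_j$ up to any power of $\rho$. By the maximum principle, and to the same accuracy, $\Lb^{-1}S^*K_\rho-Z_\rho$ is the solution of the Dirichlet problem with source $\sum_j\rho^jh_j$ and boundary values $-Z_\rho$. That solution is a polynomial in $\rho$ with coefficients in $C^\infty(\bar U)$. On $\{\dd\ge\frac12\rho^{1/2}\}$, all boundary layers are $O(\rho^\infty)$ and $S$ is a convolution, which we expand by Taylor's formula.
\end{proof}

\subsection{Multiscale integrals}
\begin{lem}\label{lem:feyn}
Let $H\in C^\infty(\bar U^n)$, let $a_j$ be integers, and consider
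\[I(\rho)=\int_{[\rho,1]^m}\int_{U^n}H(\mathbf x)\prod_{j=1}^mt_j^{a_j}K^j_{t_j}\prod_{j=m+1}^{m'}K_\rho^j\ d\mathbf x\,d\mathbf t,\]
where each local kernel $K^j$ is evaluated at some tuple of the variables $x_i$. For every $M$ there are $J$ and $P\in\Pc_J$ such that
\[|I(\rho)-P(\rho)|\lesssim\rho^M\|H\|_{C^J}\prod_j\|K^j\|_J.\]
The integer $J$ does not depend on $H$ or on the profiles.
\end{lem}

\begin{proof}
It suffices to integrate over the sector $\rho=t_0\le t_1\le\dots\le t_m\le t_{m+1}=1$. Set $s_j=t_j/t_{j+1}$ for $0\le j\le m$, so that $\rho=s_0\cdots s_m$.

\step1 The integral over $\mathbf x$ is a monomial in $\mathbf s$ with integer exponents, times a function in $C^\infty([0,1]^{m+1})$.

Localize near a point $\mathbf x^0\in\bar U^n$. Use one chart for each distinct value of the $x_i^0$, with last coordinate $\dd$ if that value lies on $\partial U$. Call $y_i$ the coordinates of $x_i$. A factor involving two distinct points $x_i^0$ is smooth in $(\mathbf x,t)$ up to $t=0$, and so is a boundary profile at an interior point. We absorb such factors in $H$, which then also depends smoothly on the $t_j$. Within a chart, $x_i-x_{i'}$ is a smooth invertible matrix times $y_i-y_{i'}$. Apart from the powers $t_j^{a_j}$, the integrand is therefore a smooth function of $(\mathbf y,\mathbf t)$, compactly supported in $\mathbf y$, and a Schwartz function of finitely many quotients $\ell(\mathbf y)/t_j$. Each linear form $\ell$ is either a difference $y_{i,c}-y_{i',c}$ of $c$-th coordinates or a normal coordinate $y_{i,d}$.

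For each chart and each $c$, split the integral according to the order of the numbers $y_{i,c}$. For a normal coordinate, include $0$ as the smallest number. Take as new variables the consecutive gaps, which range over $[0,\infty)$, together with the smallest number in each non-normal direction. Every $\ell$ is now, up to sign, a sum of gaps. Assign to each gap the smallest $t_j$ for which it occurs in some $\ell/t_j$, and assign $1$ if there is none. Divide each gap by its assigned scale.

The Jacobian is a monomial in $\mathbf s$. Each $\ell/t_j$ becomes a linear form in the rescaled gaps, whose coefficients are monomials in $\mathbf s$ with nonnegative exponents. Since gaps are nonnegative, each rescaled gap is either bounded or at most one of the $|\ell/t_j|$. Thus the integrand and all its $\mathbf s$-derivatives decay rapidly, uniformly on $[0,1]^{m+1}$.

\step2 Conclusion.
The contribution of the sector now has the form
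\[\int_{s_0\cdots s_m=\rho}\mathbf s^{\mathbf b}\,\Phi(\mathbf s)\,\frac{ds_1}{s_1}\cdots\frac{ds_m}{s_m}\]
with $\Phi$ smooth. Expand by Taylor's formula in each variable. In each resulting term, every $s_j$ appears either as a power $s_j^c$ with $c\le M$, or in a remainder that is jointly bounded by the product of the corresponding $s_j^{M+1}$. The integral of such a term is a multiplicative convolution on $(0,1]$ of powers $s^c$ and of at most one function that is $O(s^{M+1/2})$. Convolution with $s^c$ is the map
\[\varphi\mapsto\rho^c\int_\rho^1s^{-c}\varphi(s)\,\frac{ds}s.\]
It preserves $\bigcup_J\Pc_J$, and it sends $O(s^{M+1/2})$ to a multiple of $\rho^c$ plus $O(\rho^{M+1/2})$.
\end{proof}

\subsection{Gluing of expansions}
Let $I_k=[2^{-k},2^{2-k}]$.

\begin{lem}\label{lem:glue}
Let $\mathcal X$ be a Banach space and $N>0$. Suppose that $P_k\in\Pc_J\otimes\mathcal X$ satisfy $\|P_k-P_{k+1}\|\lesssim2^{-kN}$ on $I_k\cap I_{k+1}$ for large $k$. Then there is $P\in\Pc_J\otimes\mathcal X$ such that $\|P_k-P\|\lesssim k^{2J+1}2^{-kN}$ on $I_k$. It contains only terms $\e^j(\log\e)^l$ with $j<N$ that occur in the $P_k$.
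\end{lem}

\begin{proof}
Write $\e=2^{-k}t$. The functions $t^j(\log t)^l$ are linearly independent on $[1,2]$. So the coefficient of $\e^j(\log\e)^l$ in $P_k-P_{k+1}$ is $O(k^J2^{k(j-N)})$. For $j<N$, the corresponding coefficient of $P_k$ converges at this rate, and the limits define $P$. For $j\ge N$, it is $O(k^{J+1}2^{k(j-N)})$, and the term is absorbed in the error.
\end{proof}

\section{Regularity in law}\label{sec:law}

\subsection{Deformation of the noise}
Differentiating $G(rT_\mu x)$ with respect to a parameter $\mu$ of a diffeomorphism $T_\mu$ costs a factor $r$. The following coupling removes this loss. We write $\langle x\rangle=1+|x|$.

\begin{lem}\label{lem:def}
Let $1\le r\le1/\e$, and let $T_\mu$ be a smooth family of diffeomorphisms of $\R^d$ with $T_{\mu_*}=\mathrm{id}$. Assume that, at $\mu=\mu_*$ and for all $j$,
\begin{equation}\label{eq:T}
|\partial_\mu^j\nabla T_\mu(x)|+r^{-1}|\partial_\mu^j\nabla^2T_\mu(x)|\lesssim\langle x\rangle^{C_j}.
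\end{equation}
Then the field
\[G_\mu(x)=r^{d/2}\int_{\R^d}\Cc\big(r(T_\mu x-T_\mu x')\big)\,(\det\nabla T_\mu(x'))^{1/2}\,\xi(dx')\]
has the law of $G(rT_\mu\cdot)$. At $\mu=\mu_*$ and for $|x|\lesssim1/\e$, it satisfies
\[|\partial_\mu^jG_\mu(x)|+r^{-1}|\nabla\partial_\mu^jG_\mu(x)|\le X\langle x\rangle^{C_j'}.\]
\end{lem}

\begin{proof}
The change of variables $x'\mapsto rT_\mu x'$ identifies the covariance. At $\mu_*$, the integrand is supported in $|x-x'|\lesssim1/r$, where $r|\partial_\mu^j(T_\mu x-T_\mu x')|\lesssim\langle x\rangle^{C_j}$. Hence the Gaussian variables $r^{-i}\nabla^i\partial_\mu^jG_\mu(x)$, for $i\le2$, have variance bounded by a power of $\langle x\rangle$. We conclude by the Sobolev embedding on balls of radius $1/r$ and a union bound.
\end{proof}

We use this coupling to differentiate expectations in $\mu$. The exchange is legitimate for fixed $\e$. By the implicit function theorem and Schauder theory, the solutions below are smooth in $\mu$, with derivatives bounded locally by polynomials in norms of Gaussian fields.

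\begin{cor}\label{cor:int}
For all $j\ge0$ and all $x$ with $\dd(x)\ge\e$, we have $\nabla^j\E[u_\e](x)\prec\dd(x)^{-j}$.
\end{cor}

\begin{proof}
Take $r=1/\e$ and $T_\mu x'=x'+\dd(x)\chi(\frac{x'-x}{\dd(x)})\mu$, where $\chi\in C_c^\infty(B_1(0))$ and $\chi(0)=1$. For small $\mu$, these maps preserve $U$ and satisfy \eqref{eq:T}. Pull the equation back by $T_\mu$ and replace $G(rT_\mu\cdot)$ by $G_\mu$. The solution has the law of $u_\e\circ T_\mu$. Each of its $\mu$-derivatives at $0$ solves the linearized equation, with a right-hand side built from lower derivatives. By induction and Proposition~\ref{prop:reg}(iii) with $\rho=1$, all these derivatives are $\Op(1)$. Now evaluate at $x$ and take expectations.
\end{proof}

\subsection{Cumulants of vertices}
From now on we fix $0<\gamma<\frac14$ and set
\begin{equation}\label{eq:scales}
\rho=r\e,\qquad r=2^{k(1-\gamma)},\qquad\text{for }\e\in I_k.
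\end{equation}
Thus $\rho\simeq\e^\gamma$, and $r$ is constant on $I_k$.

\begin{lem}[Locality]\label{lem:loc}
Let $\Lambda\gtrsim\e^{-\delta}$ for some $\delta>0$. Then $\Psi_j(x_0,\dots,x_j)$ is negligible unless all its arguments lie in $B_{\Lambda\rho}(x_0)$. It changes by a negligible amount if the configuration is modified outside $B_{2\Lambda\rho}(x_0)$, or if the noise is resampled outside $\e^{-1}B_{2\Lambda\rho}(x_0)$.
\end{lem}

\begin{proof}
The vertex is obtained by differentiating the solution of \eqref{eq:screen} with respect to the sources $\rho^{-2}S(x_i,\cdot)$, and then applying $S$. By induction and Proposition~\ref{prop:reg}(iii), these derivatives decay exponentially, on the scale $\rho$, in the distance to each $x_i$. This is the first claim.

For the second, note that both problems satisfy Proposition~\ref{prop:reg}. The difference of their solutions, multiplied by a cutoff, solves an equation as in Lemma~\ref{lem:screen}. Its sources are $\Op(\e^{-C})$ and are supported where the cutoff varies, up to a distance $O(\rho)$. The difference is thus negligible on a slightly smaller ball. By the Schauder estimate, so is its gradient in the norms $|\cdot|_x$. We repeat this for the successive derivatives, on shrinking balls.
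\end{proof}

The next result is the main step: at a fixed ratio $r$, the law of the vertices is smooth in $\rho$, up to the boundary.

\begin{prop}\label{prop:cum}
Let $\mathfrak c(\mathbf x)$ be the joint cumulant of finitely many normalized vertices $\rho^{(d+1)j-1}\Psi_j$, regarded as a function of all their arguments. For every $M$ and all large $k$, there is a local kernel $K$, depending on $k$, such that for all $\e\in I_k$,
\[\|K\|_M\lesssim\rho^{-1},\qquad\sup_{\mathbf x}|\mathfrak c(\mathbf x)-K_\rho(\mathbf x)|\lesssim\rho^M.\]
In a smooth family, the first bound also holds for $\tau$-derivatives of order at most $M$.
\end{prop}

\begin{proof}
Let $\Lambda=2^{k\delta}$, where $\delta\ll\gamma$ is chosen last.

\step1 Localization.
By Lemma~\ref{lem:loc}, each vertex is, up to a negligible error, a function of the noise within distance $2\Lambda\rho$ of its first argument. Cumulants vanish on families that split into two independent groups. Hence $\mathfrak c$ is negligible unless all its arguments are within distance $C\Lambda\rho$ of the first one, $x_1$.

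Choose a smooth domain $U^+\Supset U$. Extend $\bar u$ and $\e^{-1}(f_\e-f_0)$ smoothly to obtain a configuration in $U^+$, with boundary data $\bar u$. Let $\mathfrak c^+$ be the corresponding cumulant. By Lemma~\ref{lem:loc}, the difference $\mathfrak c-\mathfrak c^+$ is negligible unless, in addition, $\dd(x_1)\le C\Lambda\rho$. We shall take the interior profile from $\mathfrak c^+$ and the boundary profile from $\mathfrak c-\mathfrak c^+$.

\step2 Derivative bounds.
Let $\Xi$ be a boundary chart with $\dd(\Xi(z))=z_d$. For $y\in\R^{d-1}\times\{0\}$, set
\[\Phi(y,\rho,\mathbf z)=\mathfrak c\big(\Xi(y+\rho z_1),\dots,\Xi(y+\rho z_n)\big),\]
where $\mathfrak c$ is computed with $\e=\rho/r$. Because of the cutoff in $S$, this function extends smoothly by zero to negative $z_{i,d}$. Define $\Phi^+$ in the same way from $\mathfrak c^+$, with $\Xi=\mathrm{id}$ and $y$ in a neighborhood of $\bar U$. We claim that, for $|\mathbf z|\lesssim\Lambda$ and all $j$,
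\begin{equation}\label{eq:symb}
\partial^j_{y,\rho,\mathbf z}(\Phi,\Phi^+)\prec\Lambda^{C_j}.
\end{equation}
The point is that no negative power of $\rho$ appears. We treat $\Phi$; the argument for $\Phi^+$ is the same, in $U^+$.

Write $\mu=(y,\rho)$ and fix a value $\mu_*=(y_*,\rho_*)$. In the chart, the map $z\mapsto y+\frac\rho{\rho_*}(z-y_*)$ preserves the half-space. Interpolate it with the identity by a cutoff at a fixed distance from $y_*$. For $\mu$ near $\mu_*$, this gives diffeomorphisms $\Theta_\mu$ of $\R^d$ that preserve $U$ and are smooth in $(y,\rho/\rho_*)$. In rescaled variables, set
\[T_\mu x=\rho^{-1}\big(\Theta_\mu(\Xi(y_*)+\rho_*x)-\Xi(y)\big).\]
For $|x|\le c/\rho_*$, define $z$ by $\Xi(y_*)+\rho_*x=\Xi(y_*+\rho_*z)$. Then $z$ does not depend on $\mu$, and
\[T_\mu x=\int_0^1\nabla\Xi(y+s\rho z)\,z\,ds.\]
So \eqref{eq:T} holds in this region. Elsewhere each $\mu$-derivative costs at most $\rho_*^{-1}\lesssim\langle x\rangle$, and \eqref{eq:T} holds too.

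Rescale \eqref{eq:screen} by $\rho$ around $\Xi(y)$, and pull it back by $T_\mu$ to the fixed domain $D=\rho_*^{-1}(U-\Xi(y_*))$. By stationarity and Lemma~\ref{lem:def}, we may replace the Gaussian field by $G_\mu$ without changing the law. Write
\[J_\mu=\det\nabla T_\mu,\qquad\nabla^\mu=(\nabla T_\mu)^{-T}\nabla,\qquad x_\mu=\Xi(y)+\rho T_\mu x.\]
The unknown $Z(x)=\rho^{-1}(w-\bar u)(x_\mu)$ then satisfies, for all $\psi\in H_0^1(D)$,
\[\int_DJ_\mu\Big(\nabla^\mu\psi\cdot A_0\big(\omega_0(G_\mu),\nabla\bar u(x_\mu)+\nabla^\mu Z\big)+(S_\mu\psi)(S_\mu Z-\hat v)-\rho f_{\rho/r}(x_\mu)\psi\Big)=0,\]
with boundary values $\rho^{-1}(g_{\rho/r}-g_0)(x_\mu)$. Here $\hat v$ is the rescaled source, and $S_\mu$ has kernel
\[\zeta(\dd(x_\mu)/\rho)\,\theta(T_\mu x-T_\mu x')\,J_\mu(x').\]
The function $\rho^{-1}(g_{\rho/r}-g_0)$ is a polynomial in $\rho$ with bounded coefficients. For $|x|\le c/\rho_*$, the factor $\zeta(\dd(x_\mu)/\rho)$ equals $\zeta(z_d)$, or $1$ in the case of $\Phi^+$, and so does not depend on $\mu$. Therefore, at $\mu_*$, every $\mu$-derivative of the coefficients and data is bounded by $X\langle x\rangle^C$ in the rescaled local H\"older norms.

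The normalized vertices are derivatives of $Z$ with respect to smooth sources of unit size located at the points $z_i$, tested against a function of the same kind. Consider any mixed derivative of $Z$ with respect to $\mu$, $\mathbf z$ and the amplitudes of these sources, at $\mu_*$ and zero amplitude. After subtracting a smooth extension of its boundary values, it solves the linearized screened equation with a right-hand side $\nabla\cdot F+h$. Here $F$ and $h$ are polynomials in lower derivatives of $Z$ and in derivatives of the coefficients and data. The exponential weight in Proposition~\ref{prop:reg}(iii) absorbs polynomial growth. By induction, all these derivatives are bounded by $X\langle x\rangle^C$. Cumulants are polynomials in moments, so \eqref{eq:symb} follows.

For a smooth family, include $\tau$ in $\mu$, let the chart depend on $\tau$, and let $\Theta_\mu$ map $U_{\tau_*}$ onto $U_\tau$. The argument is unchanged.

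\step3 Conclusion.
Replace $\Phi$ and $\Phi^+$ by their Taylor polynomials in $\rho$ of degree $M+1$ about $2^{-k\gamma}$. By \eqref{eq:symb}, the error for $\e\in I_k$ is $\prec\Lambda^{C_M}\rho^{M+2}$, and the polynomials are defined for all $\rho\in[0,1]$. Take $y=x_1$ for the interior profile, and let $\Xi(y)$ be the projection of $x_1$ on $\partial U$ for the boundary profile. Cut off at $|\mathbf z|\simeq\Lambda$, which is harmless by Step~1. Return to the coordinates of $\R^d$ with a partition of unity, using again that $x_i-x_1$ is a smooth invertible matrix times the difference of chart coordinates. We obtain a local kernel with $\|K\|_M\prec\Lambda^{C_M}$. It remains to choose $\delta$ small in terms of $M$ and $\gamma$.
\end{proof}

\section{Effective description of ensemble averages}

This section proves Theorem~\ref{th:wall}. We prescribe the average $\bar u$ and tune the data so as to produce it. For deterministic functions $e_\e$ on $U$, we write $e_\e=\Oi(\e^\beta)$ if for every $\delta>0$ there is $\gamma>0$ such that $|e_\e|\lesssim\e^{\beta-\delta}$ on $\{\dd\ge\e^\gamma\}$. The same then holds for all smaller $\gamma$.

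\subsection{A bootstrap}
The threshold $\e^d$ appears in the next lemma, as the product of two fluctuations.

\begin{lem}\label{lem:mean}
For some $C=C(d)$,
\[(1-\bar\Psi)\E[v_*]=\E[\Psi_0]+\rho^{-C}\Op\big(\e^d+\e^{1/2}\|\E[v_*]\|_{L^\infty}\big).\]
\end{lem}

\begin{proof}
By \eqref{eq:fix}, \eqref{eq:taylor} and $v_*=\Op(\e)$, we have on an overwhelming event
\[\|v_*-\Psi_0-\Psi_1v_*\|_{L^\infty}\le X\rho^{-1}\|v_*\|_{L^\infty}^2.\]
By Lemma~\ref{lem:fluct}, the right-hand side is $\prec\rho^{-C}(\e^d+\e\|\E[v_*]\|_{L^\infty})$, and $\E[\Psi_1v_*]=\E[\Psi_1]\E[v_*]+\Op(\e^d\rho^{-C})$. Take expectations and use \eqref{eq:contr} to replace $\E[\Psi_1]$ by $\bar\Psi$.
\end{proof}

\begin{prop}\label{prop:boot}
Suppose that $\E[u_\e]-\bar u=\Oi(\e^\beta)$, where $2\beta$ is an integer and $1\le\beta<d$. Then there is $\bar e\in C^\infty(\bar U)$, with $\bar e=0$ if $\beta$ is not an integer, such that
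\[\E[u_\e]-\bar u=\e^\beta\bar e+\Oi(\e^{\beta+1/2}).\]
In a smooth family, $\bar e$ is smooth in $\tau$.
\end{prop}

\begin{proof}
Fix a small $\delta>0$ and $m\ge0$, and set $\beta'=\beta+\frac12\le d$.

\step1 Expansion on $I_k$.
Choose $\gamma$ in \eqref{eq:scales} so small that $\rho^{-C-2}\lesssim\e^{-\delta}$ and $\|\E[v_*]\|_{L^\infty}\lesssim\e^{\beta-\delta}$. The latter is possible because $S$ only sees $\{\dd\ge\rho\}$. Applying $1+\Gamma$ in Lemma~\ref{lem:mean}, we get
\[\E[v_*]=(1+\Gamma)\E[\Psi_0]+O(\e^{\beta'-3\delta}).\]
Let $U_k=\{\dd\ge2^{-k\gamma/2}\}$, and choose $M_0>4d/\gamma$. By Corollary~\ref{cor:int} and the vanishing moments of $\theta$, we have $\E[v_*]=\E[u_\e]-\bar u+O(\e^d)$ on $U_k$. Now apply Proposition~\ref{prop:cum} to $\rho^{-1}\E[\Psi_0]$, and then Lemma~\ref{lem:Gamma}(ii). Since $r$ is constant on $I_k$, a Laurent polynomial in $\rho$ is a Laurent polynomial in $\e$. For any prescribed $m'$, we thus obtain Laurent polynomials $P_k$ in $\e$, of degree independent of $k$, such that for $\e\in I_k$,
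\begin{equation}\label{eq:Pk}
\|\E[u_\e]-\bar u-P_k(\e)\|_{L^\infty(U_k)}\lesssim\e^{\beta'-3\delta},\qquad\|P_k(\e)\|_{C^{m'}(\bar U)}\lesssim\e^{-1}.
\end{equation}

\step2 Gluing up to the boundary.
For $\e\in I_k\cap I_{k+1}$, the difference $P_k-P_{k+1}$ is $O(\e^{\beta'-3\delta})$ on $U_k$. Choose $l$ with $\gamma(l-m)/2\ge d+1$, and then $m'$ large. Interpolation on the uniformly smooth domains $U_k$ bounds the difference by $C\e^{\beta'-4\delta}$ in $C^l(U_k)$. Taylor's formula along the normals then gives
\[\|P_k-P_{k+1}\|_{C^m(\bar U)}\lesssim\e^{\beta'-4\delta}+\e^{-1}\e^{\gamma(l-m)/2}\lesssim\e^{\beta'-4\delta}.\]
By Lemma~\ref{lem:glue}, we may replace $P_k$ in the first bound of \eqref{eq:Pk} by a single Laurent polynomial $P$, at the price of an error $O(\e^{\beta'-5\delta})$. Its coefficients lie in $C^m(\bar U)$ and its exponents are integers less than $\beta'$. By assumption, no exponent is less than $\beta$. Hence $P=\e^\beta\bar e$, with $\bar e=0$ unless $\beta$ is an integer. The function $\bar e=\lim\e^{-\beta}(\E[u_\e]-\bar u)$ does not depend on $\delta$ or $m$, and the claim follows. For a family, run the same argument in the variables $(x,\tau)$.
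\end{proof}

\subsection{Proof of Theorem~\ref{th:wall}}
The proof has four steps.

\step1 Tuning the data.
Given $U$ and $\bar u\in C^\infty(\bar U)$, start from the data $f_0=-\nabla\cdot\bar A(\nabla\bar u)$ and $g_0=\bar u$. By Proposition~\ref{prop:reg}(i), $\E[u_\e]-\bar u=\Oi(\e)$. Suppose that data of degree less than $n$ in $\e$ achieve $\E[u_\e]-\bar u=\Oi(\e^n)$, where $1\le n<d$. Let $\bar e$ be given by Proposition~\ref{prop:boot}, and define
\begin{equation}\label{eq:defFW}
\Fc_n[\bar u]=-\Lb\bar e,\qquad\Wc_n[\bar u]=-\bar e|_{\partial U}.
\end{equation}
Add $\e^n(\Fc_n[\bar u],\Wc_n[\bar u])$ to the data. By smooth dependence on the data, the solution changes by $-\e^nz+\Op(\e^{2n})$, where $\mathcal Lz=\Lb\bar e$ and $z=\bar e$ on $\partial U$. Proposition~\ref{prop:reg}(ii) with $\rho=1$ gives $\|z-\bar e\|_{L^2}\prec\e^{1/2}$. Interpolating with Corollary~\ref{cor:int}, we see that the average changes by $-\e^n\bar e+\Oi(\e^{n+1/2})$. The new configuration therefore satisfies $\E[u_\e]-\bar u=\Oi(\e^{n+1/2})$, and Proposition~\ref{prop:boot} improves this to $\Oi(\e^{n+1})$. By induction, the data given by the left-hand sides of \eqref{eq:eff} achieve
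\begin{equation}\label{eq:tuned}
\E[u_\e]=\bar u+\Oi(\e^d).
\end{equation}
Over smooth families, this bound is uniform, and $\Fc_n[\bar u]$ and $\Wc_n[\bar u]$ are smooth in the parameter.

\step2 Locality.
Suppose that $(U,\bar u)$ and $(U',\bar u')$ coincide near a point $x_0\in\bar U$. We show by induction on $n$ that the corresponding $\Fc_n$ and $\Wc_n$ coincide near $x_0$. Assume that the data of degree less than $n$ agree near $x_0$. By Lemma~\ref{lem:loc}, $\E[\Psi_0]-\E[\Psi_0']$ is negligible near $x_0$.

Let $z\in H_0^1(U)$ solve $(\Lb+\Mc)z=\Mc\bar e$. By Lemma~\ref{lem:screen}, it is uniformly bounded. The same lemma, applied to $\chi\bar e-z$ with $\chi\in C_c^\infty(U)$, shows that $z\to\bar e$ pointwise in $U$ as $\rho\to0$. For small $\gamma$, insert $\E[v_*]=\e^nS\bar e+O(\e^{n+1/3})$ in Lemma~\ref{lem:mean}. As $Sz=\bar\Psi S\bar e$, we obtain, uniformly in $U$,
\[\Lb z=\rho^{-2}S^*(1-\bar\Psi)S\bar e=\rho^{-2}\e^{-n}S^*\E[\Psi_0]+o(1).\]
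Define $z'$ in $U'$ in the same way. Near $x_0$, the difference $z-z'$ is bounded, vanishes on $\partial U$, and satisfies $\Lb(z-z')\to0$ uniformly. By elliptic regularity, it is equicontinuous there, up to the boundary. Its limit $\bar e-\bar e'$ is thus $\Lb$-harmonic and vanishes on $\partial U$ near $x_0$. By \eqref{eq:defFW}, this is the claim.

\step3 Structure of the operators.
We use a scaling argument familiar from the theory of heat invariants \cite{ABP}. The construction commutes with translations, by stationarity, and is unchanged by adding a constant to $\bar u$. The dilation $u\mapsto u_s=s^{-1}u(s\cdot)$ transforms \eqref{eq:main} into the same problem in $U/s$, with $\e$ replaced by $\e/s$. Hence
\[\Fc_n[\bar u_s](0)=s^{n+1}\Fc_n[\bar u](0),\qquad\Wc_n[\bar u_s](0)=s^{n-1}\Wc_n[\bar u](0).\]

Consider $\Wc_n$ at a boundary point $0$, where $\partial U$ is the graph of a function $h$ over its tangent plane and $\bar u(0)=0$. By Step~2, its value is a function $W(\mathbf u)$ of the germ of $\mathbf u=(\bar u,h)$, and of $\nu(0)$. Any smooth family of such germs extends, by cutoffs, to a smooth family of configurations. So $W$ is smooth along such families.

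Let $\mathbf p$ be the Taylor polynomial of $\mathbf u$ of degree $n$. Then $\mathbf u_s=\mathbf p_s+s^n\mathbf r_s$, where $\mathbf r_s$ is smooth in $s\in[0,1]$. Smoothness along the family $(s,\tau)\mapsto\mathbf p_s+\tau\mathbf r_s$ gives
\[s^{n-1}\big(W(\mathbf u)-W(\mathbf p)\big)=W(\mathbf u_s)-W(\mathbf p_s)=O(s^n),\]
so that $W(\mathbf u)=W(\mathbf p)$. Thus $W$ is a smooth function of $\nu$ and of finitely many Taylor coefficients. Differentiating $W(\mathbf p_s)=s^{n-1}W(\mathbf p)$ exactly $n-1$ times at $s=0$, we find that it is a polynomial of weight $n-1$ in the coefficients of order at least two. The coefficients of $h$ are polynomials, of the same weight, in the derivatives of $\dd$ at $0$. Hence $\Wc_n$ is a wall operator of weight $n-1$. The same argument, with Taylor polynomials of degree $n+2$, shows that $\Fc_n$ is a bulk operator of weight $n+1$.

\step4 Conclusion.
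Given $f$ and $g$, apply \eqref{eq:tuned} to the smooth family $\bar u^\tau=\sum_{n<d}\tau^n\bar u_n$, and set $\tau=\e$. By the definition of $\bar u^\e$, the tuned data differ from $(f,g)$ by $O(\e^d)$. By the maximum principle, the two solutions also differ by $O(\e^d)$. This proves \eqref{eq:th1} for $m=0$, and interpolation with Corollary~\ref{cor:int} gives all $m$. The last assertion of the theorem follows from Lemma~\ref{lem:fluct}.\qed

\section{At the threshold and beyond}

\subsection{Proof of Theorem~\ref{th:opt}}
The fluctuations of $u_\e'$ reach $\partial U$, and suppressing them there costs an energy of order $\e^d$. To make this precise, write $a_\e=a_0(G(\frac\cdot\e))$ and extend $u_\e$ by zero. Testing both equations with $u_\e$, and the second also with $u_\e'$, we get
\[\int f_\e(u_\e'-u_\e)=\int_{U'}\nabla(u_\e'-u_\e)\cdot a_\e\nabla(u_\e'-u_\e)\gtrsim\|u_\e'\|_{L^2(U'\setminus U)}^2.\]
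Fix $e\ne0$ and $\bar z\in C_c^\infty(U')$ with $\bar z(x)=e\cdot x$ near $\bar U$. Then $\psi=\Lb\bar z$ is supported in $U'\setminus\bar U$. With $Y=\int\psi u_\e'$, we deduce that
\[\|\E[u_\e']-\E[u_\e]\|_{L^2(V)}\gtrsim\E[Y^2].\]

Let $\chi\in C_c^\infty(U)$ and $h=\chi(\e\cdot)$. Let $z_\e\in H_0^1(U')$ solve $-\nabla\cdot a_\e\nabla z_\e=\psi$. Gaussian integration by parts gives
\[\E\Big[Y\int h\,\xi\Big]=-\E\int_{U'}(\Cc*h)(\tfrac\cdot\e)\ \nabla z_\e\cdot a_0'(G(\tfrac\cdot\e))\nabla u_\e'.\]
The function $(\Cc*h)(\frac\cdot\e)$ converges uniformly to $\chi\int\Cc$, and the homogenized limits of $z_\e$ and $u_\e'$ are $\bar z$ and $\bar u$. By the classical corrector theorem in $L^2(\Omega\times U')$ \cite{PV}, the right-hand side converges to
\[-\Big(\int\Cc\Big)\int\chi\,e\cdot\Theta\nabla\bar u,\qquad\text{where }\Theta_{ij}=\E\big[(e_i+\nabla\phi_{e_i})\cdot a_0'(G)(e_j+\nabla\phi_{e_j})\big].\]
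The matrix $\Theta$ is positive definite, and $\bar u$ is nonzero with compact support. So $\chi=e\cdot\Theta\nabla\bar u$ does not vanish identically, and for this choice the limit is nonzero. Since $\int h\,\xi$ has variance $\e^{-d}\|\chi\|_{L^2}^2$, the Cauchy--Schwarz inequality gives $\E[Y^2]\gtrsim\e^d$.\qed

\subsection{Proof of Theorem~\ref{th:all}}
Let $\bar u$ be the homogenized solution. Fix $N$, and take $\gamma=\frac1{30d}$ in \eqref{eq:scales} and $M_0\ge N/\gamma$. For $\psi\in C_c^\infty(U)$ and small $\e$,
\[\int\psi\,(u_\e-\bar u)=\int\psi\,v_*+O(\e^N\|\psi\|_{C^{M_0}}).\]
It therefore suffices to expand moments of $v_*$.

\step1 A finite iteration.
For an integer $L$, define the random polynomial map
\[\mathcal T(v)=(1+\Gamma)\sum_{j=0}^L\frac1{j!}\Psi_j(v,\dots,v)-\Gamma v.\]
By \eqref{eq:fix} and \eqref{eq:taylor}, $v_*-\mathcal T(v_*)=\Op(\rho^{-1}(\e/\rho)^{L+1})$. By \eqref{eq:contr}, the linear part of $\mathcal T$ is $(1+\Gamma)(\Psi_1-\bar\Psi)$, whose norm is $\prec\e^{1/2}\rho^{-5-d/2}\lesssim\e^{2/5}$. Also $\mathcal T(0)=\Op(\e\rho^{-2})$. Hence, on an overwhelming event, $\mathcal T$ maps the ball of radius $\e^{3/4}$ in $L^\infty(U)$ into itself, with Lipschitz constant at most $\e^{1/3}$. For $L$ large in terms of $N$, the $L$-th iterate satisfies
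\[v_*=\mathcal T^L(0)+\Op(\e^N).\]

\step2 Expansion of moments.
The function $\mathcal T^L(0)$ is a finite sum of integrals of products of vertices and kernels of $\Gamma$. Expand the expectation in $\E[\prod_i\int\psi_i\mathcal T^L(0)]$ into products of joint cumulants of vertices. Replace each cumulant by a local kernel using Proposition~\ref{prop:cum}, and decompose each $\Gamma$ by Lemma~\ref{lem:Gamma}(i). Up to integer powers of $\rho$, every term is then an integral as in Lemma~\ref{lem:feyn}.

The number of factors depends only on $L$ and $l$. Each cumulant kernel has norm $\lesssim\rho^{-1}$, whichever seminorm is prescribed. The total loss is therefore $\rho^{-C(L,l)}$, independently of the order of expansion. We first choose $M$ in Lemma~\ref{lem:feyn} to beat this loss, and then choose the order in Proposition~\ref{prop:cum} larger than $M$ and the resulting $J$.

On $I_k$, a polynomial in $\rho^{\pm1}$ and $\log\rho$ is a polynomial in $\e^{\pm1}$ and $\log\e$. We obtain $P_k\in\Pc_{J'}$, with $J'$ independent of $k$, such that
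\begin{equation}\label{eq:window}
\Big|\E\Big[\prod_i\int\psi_i(u_\e-\bar u)\Big]-P_k(\e)\Big|\lesssim\e^N\prod_i\|\psi_i\|_{C^{J'}}\qquad\text{for }\e\in I_k,
\end{equation}
uniformly over $\psi_i$ supported in a fixed compact subset of $U$. Since $N$ is arbitrary, Lemma~\ref{lem:glue} proves the claim on moments.

\step3 Strong norms.
Let $F(\e)=\chi\E[u_\e]$, where $\chi\in C_c^\infty(U)$ equals $1$ on $V$. Let $\Pi_k$ be the orthogonal projection of $L^2(I_k)$ onto $\Pc_{J'}$. As $\Pc_{J'}$ is invariant under dilations, $\Pi_k$ is bounded on $L^\infty(I_k)$ uniformly in $k$, also for vector-valued functions. By \eqref{eq:window} with $l=1$, the difference $F-\Pi_kF$ is $O(\e^N)$ in some negative Sobolev space. By Corollary~\ref{cor:int}, it is $O(\e^{-1})$ in every positive one. By interpolation, it is $O(\e^{N-1})$ in $C^m$. Lemma~\ref{lem:glue} in $C^m(\bar V)$ concludes the proof.\qed

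\begin{thebibliography}{99}
\bibitem{AFK} S.~Armstrong, S.~Ferguson, and T.~Kuusi. Higher-order linearization and regularity in nonlinear homogenization. \emph{Arch. Ration. Mech. Anal.} 237, 2020.
\bibitem{AHKM} S.~Armstrong, A.~Hannukainen, T.~Kuusi, and J.-C.~Mourrat. An iterative method for elliptic problems with rapidly oscillating coefficients. \emph{ESAIM Math. Model. Numer. Anal.} 55, 2021.
\bibitem{AKM} S.~Armstrong, T.~Kuusi, and J.-C.~Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.
\bibitem{AKMP} S.~Armstrong, T.~Kuusi, J.-C.~Mourrat, and C.~Prange. Quantitative analysis of boundary layers in periodic homogenization. \emph{Arch. Ration. Mech. Anal.} 226, 2017.
\bibitem{AS} S.~Armstrong and C.~Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.
\bibitem{ABP} M.~Atiyah, R.~Bott, and V.~K.~Patodi. On the heat equation and the index theorem. \emph{Invent. Math.} 19, 1973.
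\bibitem{AL} M.~Avellaneda and F.-H.~Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.
\bibitem{BFJR1} P.~Bella, J.~Fischer, M.~Josien, and C.~Raithel. Boundary layer estimates in stochastic homogenization. Preprint, 2024.
\bibitem{BFJR2} P.~Bella, J.~Fischer, M.~Josien, and C.~Raithel. Regularity theorems for random elliptic operators on domains. arXiv:2604.01209.
\bibitem{B} J.~Bourgain. On a homogenization problem. \emph{J. Stat. Phys.} 172, 2018.
\bibitem{BS} J.~Br\"uning and R.~Seeley. Regular singular asymptotics. \emph{Adv. Math.} 58, 1985.
\bibitem{CG} N.~Clozeau and A.~Gloria. Quantitative nonlinear homogenization: control of oscillations. \emph{Arch. Ration. Mech. Anal.} 247, 2023.
\bibitem{CJOX} N.~Clozeau, M.~Josien, F.~Otto, and Q.~Xu. Bias in the representative volume element method: periodize the ensemble instead of its realizations. arXiv:2205.14214.
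\bibitem{CD} J.~G.~Conlon and M.~Dabkowski. On regularity of averaged Green's functions in homogenization of elliptic PDE. arXiv:2610.01656.
\bibitem{Co} K.~Costello. \emph{Renormalization and effective field theory}. Amer. Math. Soc., 2011.
\bibitem{D} M.~Duerinckx. Non-perturbative approach to the Bourgain--Spencer conjecture in stochastic homogenization. arXiv:2102.06319.
\bibitem{DGL} M.~Duerinckx, A.~Gloria, and M.~Lemm. A remark on a surprising result by Bourgain in homogenization. \emph{Comm. Partial Differential Equations} 44, 2019.
\bibitem{DLP} M.~Duerinckx, M.~Lemm, and F.~Pagano. On Bourgain's approach to stochastic homogenization. arXiv:2406.09909.
\bibitem{DO} M.~Duerinckx and F.~Otto. Higher-order pathwise theory of fluctuations in stochastic homogenization. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 8, 2020.
\bibitem{FN} J.~Fischer and S.~Neukamm. Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems. \emph{Arch. Ration. Mech. Anal.} 242, 2021.
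\bibitem{FR} J.~Fischer and C.~Raithel. Liouville principles and a large-scale regularity theory for random elliptic operators on the half-space. \emph{SIAM J. Math. Anal.} 49, 2017.
\bibitem{GK} K.~Gaw\k{e}dzki and A.~Kupiainen. A rigorous block spin approach to massless lattice theories. \emph{Comm. Math. Phys.} 77, 1980.
\bibitem{GM} D.~G\'erard-Varet and N.~Masmoudi. Homogenization and boundary layers. \emph{Acta Math.} 209, 2012.
\bibitem{GG} M.~Giaquinta and E.~Giusti. Global $C^{1,\alpha}$-regularity for second order quasilinear elliptic equations in divergence form. \emph{J. Reine Angew. Math.} 351, 1984.
\bibitem{Gr} P.~Greiner. An asymptotic expansion for the heat equation. \emph{Arch. Ration. Mech. Anal.} 41, 1971.
\bibitem{Gri} D.~Grieser. Notes on heat kernel asymptotics. Lecture notes, 2004.
\bibitem{Gu} Y.~Gu. High order correctors and two-scale expansions in stochastic homogenization. \emph{Probab. Theory Related Fields} 169, 2017.
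\bibitem{H} K.~Hepp. Proof of the Bogoliubov--Parasiuk theorem on renormalization. \emph{Comm. Math. Phys.} 2, 1966.
\bibitem{KL} J.~Kim and M.~Lemm. On the averaged Green's function of an elliptic equation with random coefficients. \emph{Arch. Ration. Mech. Anal.} 234, 2019.
\bibitem{MV} S.~Moskow and M.~Vogelius. First-order corrections to the homogenised eigenvalues of a periodic composite medium. A convergence proof. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127, 1997.
\bibitem{MT} F.~Murat and L.~Tartar. $H$-convergence. In \emph{Topics in the mathematical modelling of composite materials}. Birkh\"auser, 1997.
\bibitem{PV} G.~Papanicolaou and S.~R.~S.~Varadhan. Boundary value problems with rapidly oscillating random coefficients. In \emph{Random fields (Esztergom, 1979)}. North-Holland, 1981.
\bibitem{SZ} Z.~Shen and J.~Zhuge. Boundary layers in periodic homogenization of Neumann problems. \emph{Comm. Pure Appl. Math.} 71, 2018.
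\end{thebibliography}

\end{document}
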